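\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,microtype}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem,sectsty}
\usepackage[a4paper,total={6in,8.5in}]{geometry}
\usepackage{hyperref}
\sectionfont{\centering}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Mbar}{\overline{\mathcal M}}
\newcommand{\Hbar}{\overline{\mathcal H}}
\newcommand{\Acal}{\mathcal A}
\newcommand{\cO}{\mathcal O}
\newcommand{\cC}{\mathcal C}
\newcommand{\cT}{\mathcal T}
\newcommand{\fM}{\mathfrak M}
\newcommand{\fP}{\mathfrak P}
\newcommand{\fU}{\mathfrak U}
\newcommand{\fO}{\mathfrak O}
\newcommand{\fL}{\mathfrak L}
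\newcommand{\fZ}{\mathfrak Z}
\newcommand{\bbA}{\mathbf A}
\newcommand{\bbP}{\mathbf P}
\newcommand{\Gm}{\mathbf G_m}
\newcommand{\Rpi}{\mathbf R\pi_*}
\newcommand{\Punct}{\operatorname{Punct}}
\newcommand{\Orb}{\operatorname{Orb}}
\newcommand{\Wit}{\operatorname{Wit}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\CT}{\operatorname{CT}}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\refc}{\mathrm{ref}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\crit}{\mathrm{crit}}
\newcommand{\res}{\mathrm{res}}
\newcommand{\proofstep}[1]{\par\smallskip\noindent\emph{#1.}\enspace}

\title{\textbf{NEGATIVE CONTACTS IN ALL GENERA: A COMPARISON OF PUNCTURED AND ROOT-STACK THEORIES OF LANDAU--GINZBURG PAIRS}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $X$ be a smooth complex variety with a $\Gm$-action, an invariant smooth divisor $D$, and a potential $W$ of weight one. We compare the cosection-localized virtual cycles of the root stacks of $(X,D,W)$ with a localized form of the refined punctured cycle of Battistella--Nabijou--Ranganathan. In every genus and for all signed contact orders, the normalized root-stack cycle is eventually polynomial in the root order, and its constant coefficient is the punctured cycle. The identity holds on the critical locus of the common moduli space. For $W=0$ it removes the genus-one hypothesis from Wang's comparison with the Fan--Wu--You cycle. For the affine line we compute the punctured side: negative contacts become poles with zero residue, and the class of every stratum of residueless meromorphic differentials is, up to sign, a constant coefficient of Witten's spin class.
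\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Negative contacts and earlier comparisons}

There are two ways to give a curve negative contact with a smooth divisor $D\subset X$. Abramovich--Chen--Gross--Siebert use punctured logarithmic maps \cite{ACGS}, whose moduli space carries the refined cycle of Battistella--Nabijou--Ranganathan (BNR) \cite[Definition~1.13]{BNR}. Fan--Wu--You use twisted maps to the root stack $X_{D,N}$, with a contact $\mu$ recorded by the age $\mu/N$ modulo $1$. Their cycle $\mathfrak c_\Gamma(X/D)$ is the constant coefficient in $N$ of the normalized orbifold cycle \cite[Theorems~3.1 and~3.13]{FWY}.

When no contact is negative, the two theories agree. This is due to Abramovich--Cadman--Wise in genus zero \cite{ACW} and to Tseng--You in all genera \cite{TY}, together with the logarithmic/relative comparison \cite{AMW}. With negative contacts, BNR proved agreement in genus zero and suggested that it persists in higher genus \cite[Introduction and Theorem~A]{BNR}. Wang proved it in genus one \cite[Theorem~1.3]{Wang}, building on Crumplin's description of the universal orbifold space \cite{Crumplin}. For other recent work on the refined cycle, see \cite{HHS,Johnston}.

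\subsection{The problem for Landau--Ginzburg pairs}

Root stacks also occur in Landau--Ginzburg theory. The model $([\bbA^1/\mu_N],z^N)$, which defines Witten's $N$-spin class, is the $N$th root of the affine line at the origin, with the coordinate as potential. The moduli spaces of such a theory need not be proper. Its invariants come from a cycle localized by a cosection on the critical locus \cite{KL,CLL}, which contains more information than the ordinary virtual cycle. Chen--Janda--Ruan have developed logarithmic and punctured Landau--Ginzburg theories along a divisor where the potential has a pole \cite{CJR,CJRp}. We consider a divisor along which the potential is regular, and ask whether the constant coefficient is still a punctured cycle.

Wang's argument uses that the universal orbifold space for nonnegative contacts has the expected dimension in genus one. This fails in higher genus. We replace the analysis of its components by an identity in the Chow group of a suitable closed substack of the stack of line--section pairs. That identity involves no target, so it can be pulled back by a cosection-localized operation as well as by an ordinary one.

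\subsection{Main results}

\paragraph{Numerical data.}
Fix a genus $g\ge0$, markings $x_1,\dots,x_n$ with $n\ge1$, and contacts $\mu_1,\dots,\mu_n\in\mathbf Z$. Interior markings have $\mu_i=0$. Put
\[
 P=\{i:\mu_i<0\},\qquad m=|P|.
\]
Root orders satisfy $N>\max_i|\mu_i|$. A function of $N$ with values in a rational Chow group is \emph{eventually polynomial} if it equals a polynomial for all large $N$. We write $\CT_N$ for the constant coefficient of that polynomial.

\paragraph{The universal comparison.}
Let $\fU$ classify $n$-pointed prestable curves of genus $g$ with a line bundle $M$ of degree $\sum\mu_i$ and a section $t$ that vanishes at every $x_i$ with $\mu_i\neq0$. Let $\fL$ be the stack of basic punctured maps to $\Acal=[\bbA^1/\Gm]$ with these contacts. Let $\fO_N$ be the stack of twisted maps to the $N$th root of $\Acal$ with the corresponding ages. There are proper morphisms
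\[
 \varrho:\fL\longrightarrow\fU,\qquad \tau_N:\fO_N\longrightarrow\fU,
\]
and we keep these names for their base changes. Call $\psi:B\to\fU$ \emph{polarized} if $B$ is a Deligne--Mumford stack of finite type and the curve over $B$ has a relatively ample line bundle. Bivariant classes are recalled in Section~\ref{subsec:chow}; virtual pullbacks are the basic examples.

\begin{theorem}[Universal comparison]\label{thm:universal}
Let $\psi:B\to\fU$ be polarized, and let $c$ be any bivariant class for $\psi$. Then $N^m\tau_{N*}\,c[\fO_N]^{\vir}$ is eventually polynomial, of degree at most $\max(0,2g-1)$, and
\[
 \varrho_*\,c[\fL]^{\refc}
 =\CT_N\bigl(N^m\tau_{N*}\,c[\fO_N]^{\vir}\bigr)
 \qquad\text{in }A_*(B).
\]
\end{theorem}

\paragraph{The geometric cycle comparison.}
A \emph{Landau--Ginzburg pair} $(X,D,W)$ is a smooth quasi-projective variety with a $\Gm$-action, an invariant smooth divisor, and a regular function with $W(\lambda x)=\lambda W(x)$. For a pointed prestable curve $C$, let $X_C\to C$ be the fibre bundle with fibre $X$ associated with $\omega_{\log}=\omega_C(\sum x_i)$. An \emph{R-map} is a section $f$ of $X_C$. Then $W(f)$ is a section of $\omega_{\log}$, and the residue trivialization at $x_i$ gives a point $f(x_i)\in X$.

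Choose smooth closed subvarieties $V_i\subset W^{-1}(0)$ such that $V_i\subset D$ if $\mu_i\ne0$, and $V_i$ is transverse to $D$ if $\mu_i=0$. Consider the stack of R-maps with $f(x_i)\in V_i$ and $\deg f^*\cO(D)=\sum\mu_i$. It maps to $\fU$ by $f\mapsto f^*(\cO(D),s_D)$. Let $B$ be any polarized open substack; the choice of $B$ is the choice of a stability condition. The spaces of punctured R-maps and of twisted R-maps to $X_{D,N}$ are
\begin{equation}\label{eq:spaces}
 \Punct=B\times_\fU\fL,\qquad \Orb_N=B\times_\fU\fO_N.
\end{equation}
Let $B^{\crit}\subset B$ consist of the R-maps that land in the zero locus of $dW\in H^0(X,\Omega_X(\log D))$. Section~\ref{sec:geometric} recalls the Kiem--Li cycle $[\Orb_N]^{\vir}_{\loc}$ and defines the localized refined cycle $[\Punct]^{\refc}_{\loc}$. Both lie over $B^{\crit}$.

\begin{theorem}[Negative-contact comparison with a potential]\label{thm:main}
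For every Landau--Ginzburg pair, every genus, and all signed contacts, the class $N^m\tau_{N*}[\Orb_N]^{\vir}_{\loc}$ is eventually polynomial, of degree at most $\max(0,2g-1)$, and
\[
 \varrho_*[\Punct]^{\refc}_{\loc}
 =\CT_N\bigl(N^m\tau_{N*}[\Orb_N]^{\vir}_{\loc}\bigr)
 \qquad\text{in }A_*(B^{\crit}).
\]
\end{theorem}

Gromov--Witten theory is the case of the trivial action and $W=0$. For projective $X$ and $\Gamma=(g,\beta,\boldsymbol\mu)$ with $D\cdot\beta=\sum\mu_i$, let $B_\Gamma\subset\Mbar_{g,n}(X,\beta)$ be defined by $f(x_i)\in D$ for $\mu_i\ne0$.

\begin{corollary}[The case of zero potential]\label{cor:GW}
In every genus,
\[
 \varrho_*[\Punct_\Gamma(X\mid D)]^{\refc}
 =\mathfrak c_\Gamma(X/D)
 =\CT_N\bigl(N^m\tau_{N*}[\Mbar_\Gamma(X_{D,N})]^{\vir}\bigr)
 \quad\text{in }A_*(B_\Gamma).
\]
\end{corollary}

For $g=1$ this is \cite[Theorem~1.3]{Wang}.

\paragraph{The affine line.}
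Let $2g-2+n>0$, and let $\alpha_1,\dots,\alpha_n$ be integers different from $-1$ with sum $2g-2$. Put $\mu_i=\alpha_i+1$, so that $m$ counts the negative $\alpha_i$. Let $\mathcal H^{\res}_g(\alpha)\subset\mathcal M_{g,n}$ be the locus where $\sum\alpha_ix_i$ is the divisor of a meromorphic differential whose residues all vanish. Its closure has codimension $g-1+m$, and Buryak--Rossi--Zvonkine showed that the classes of these closures form a partial cohomological field theory \cite{BRZ}. Let $\Wit^N_g(\alpha)\in A^{g-1+m}(\Mbar_{g,n})$ be Witten's $N$-spin class, normalized as in \cite{PPZ}, with insertions
\begin{equation}\label{eq:insertions}
 a_i=\alpha_i\quad(\alpha_i\ge0),\qquad a_i=N+\alpha_i\quad(\alpha_i\le-2).
\end{equation}

\begin{theorem}[Witten's class and residueless differentials]\label{thm:witten}
The class $N^{g-1+m}\Wit^N_g(\alpha)$ is eventually polynomial, of degree at most $\max(0,2g-1)$, and
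\[
 \CT_N\bigl(N^{g-1+m}\Wit^N_g(\alpha)\bigr)
 =(-1)^g\,[\Hbar^{\res}_g(\alpha)]
 \qquad\text{in }A^{g-1+m}(\Mbar_{g,n}).
\]
\end{theorem}

\begin{remark}[The holomorphic case]
For $m=0$ this formula was conjectured by Janda--Pandharipande--Pixton--Zvonkine \cite[Conjecture~A.1]{PPZ}, and a proof through the logarithmic gauged linear sigma model has been announced; see \cite{CJRS,CJR}. We claim no priority for that case. Our concern is $m>0$, where the negative contacts produce the residue conditions.
\end{remark}

\begin{remark}[Scope]
We do not treat normal crossings divisors or targets $X$ with their own orbifold structure. The assumption $n\ge1$ keeps stabilizers affine and excludes no case with a negative contact.
\end{remark}

\subsection{Proof strategy}

\begin{enumerate}[label=\textbf{Step \arabic*.},leftmargin=*]
\item \textbf{Replace the universal target by projective pairs.}
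Section~\ref{sec:setup} constructs smooth charts that detect Chow classes. It combines the projective realization in \cite[Lemma~5.7]{Wang} with the approximation of the Picard stack used in \cite{BHPSS}.

\item \textbf{Reduce all contacts to zero.}
Section~\ref{sec:zero} exhibits both signed spaces as zero loci in spaces with no contacts. This is BNR's positivisation \cite[Section~4.3]{BNR}, in the form of \cite[Section~3]{Wang}.

\item \textbf{Compare the contact-zero cycles with supports.}
Section~\ref{sec:support} follows the degeneration and localization argument of Tseng--You \cite{TY}, which rests on \cite{JPPZ}. We show that it takes place on the locus where the section has no isolated smooth zero. On that locus the negative contacts can be restored. For numerical invariants, the degree bound $2g-1$ goes back to \cite{TY2}.

\item \textbf{Introduce the potential.}
Section~\ref{sec:geometric} shows that one localized pullback, independent of $N$, produces the cycles of all the root stacks.

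\item \textbf{Turn the puncturing equations into residue equations.}
Section~\ref{sec:line} uses the residue theorem to enlarge the cosection for the affine line. A dimension count then determines the punctured cycle.
\end{enumerate}

\section{Universal stacks and conventions}\label{sec:setup}

\subsection{Chow groups and bivariant classes}\label{subsec:chow}

The ground field is $\mathbf C$, and Chow groups have rational coefficients. For Artin stacks we use \cite{Kresch}. A class on a stack locally of finite type means a compatible system of classes on its finite-type opens. Universal curves are denoted by $\pi$.

A \emph{bivariant class} for $\psi:B\to\fU$ consists of linear maps
\[
 c:A_*(Y)\longrightarrow A_*(B\times_\fU Y),
\]
one for each finite-type stack $Y$ of Deligne--Mumford type over $\fU$. We require only that they commute with smooth representable pullback, and with proper pushforward between Deligne--Mumford stacks.

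A section $a$ of a line bundle on $Y$ defines a localized first Chern class $\operatorname{div}(a):A_k(Y)\to A_{k-1}(\{a=0\})$. It commutes with proper pushforward and flat pullback, and $\operatorname{div}(a^N)=N\operatorname{div}(a)$ \cite[Section~2.3]{Fulton}. For a section $a$ of a line bundle on a family of pointed curves, put $\delta(a)=\prod_{p\in P}\operatorname{div}(a(x_p))$. As in \cite[Lemma~3.6]{Wang}, the normalizing factor will come from
\begin{equation}\label{eq:power}
 \delta(a^N)=N^m\delta(a).
\end{equation}

\subsection{Line--section pairs and their enhancements}

Let $\fP$ classify $n$-pointed prestable curves of genus $g$ with a line bundle $M_0$ of total degree zero. Put $M=M_0(\sum\mu_ix_i)$. Then $\fU$, and two further stacks $\fU^0$ and $\fU^-$, are the stacks over $\fP$ of sections of
\[
 M\Bigl(-\sum_{\mu_i\ne0}x_i\Bigr),\qquad M_0,\qquad
 M_0\Bigl(\sum_{p\in P}(\mu_p-1)x_p\Bigr),
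\]
respectively. The third line bundle is obtained from either of the others by subtracting a relative effective divisor. Hence there are closed immersions
\begin{equation}\label{eq:roof}
 \fU^0\longleftarrow\fU^-\longrightarrow\fU.
\end{equation}

An object of $\fO_N$ is a twisted curve $\cC$ with a line bundle $L$ and a section $s$. The stabilizers act faithfully on $L$, the age at $x_i$ is $\mu_i/N$ modulo $1$, and $(L,s)^{\otimes N}$ descends to an object $(M,t)$ of $\fU$. The virtual class is defined by $(\Rpi L)^\vee$ over the smooth stack of pairs $(\cC,L)$. Marking gerbes are not trivialized.

Write $\fO^0_N$ and $\fL^0$ for the orbifold and logarithmic stacks with all contacts zero. They map to $\fU^0$, and their universal pairs carry the subscript $0$. An object of $\fL^0$ is a logarithmic curve with a section $h_0$ of its characteristic sheaf, subject to basicness, and $(M_0,t_0)$ is the pair associated with $h_0$. This stack is logarithmically \'etale over the stack $\fM_{g,n}$ of prestable curves \cite{AW}, so it is reduced of pure dimension $3g-3+n$. Near any smooth point of a fibre, $h_0$ is pulled back from the base. In particular there is a canonical isomorphism
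\begin{equation}\label{eq:constant}
 (M_0,t_0)\simeq\pi^*x_i^*(M_0,t_0)\qquad\text{near }x_i.
\end{equation}

Let $\fZ\subset\fU^0$ be the locus where $t_0$ has no isolated zero at a smooth point, marked or not. Near such a zero, $\{t_0=0\}$ is a relative Cartier divisor and so is flat over the base. Thus $\fZ$ is closed. It contains the image of $\fL^0$. Over a finite-type open of $\fU^0$ it also contains the image of $\fO_N^0$ for large $N$. Indeed, an isolated smooth zero of $s_0^N$ forces $M_0$ to have degree at least $N$ on some component.

\subsection{Projective charts}

For $a,e\ge1$, let $Q\subset\Mbar_{g,n}(\bbP^a\times\bbP^a,(e,e))$ be the open substack where $f^*\cO(1,0)$ and $f^*\cO(0,1)$ have no first cohomology. Map it to $\fP$ by $M_0=f^*\cO(1,-1)$. We call $Q$ a \emph{chart} and use the subscript $Q$ for base change along $Q\to\fP$.

Let $\fP'\to\fP$ classify a second line bundle $H$, of degree $e$, with $H^1(H)=H^1(H\otimes M_0)=0$. This morphism is smooth, and $Q$ is open in the vector bundle
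\begin{equation}\label{eq:bundle}
 \bigl(\pi_*(H\otimes M_0)\oplus\pi_*H\bigr)^{\oplus(a+1)}
\end{equation}
over $\fP'$. So $Q\to\fP$ is smooth. It is representable, and the charts cover $\fP$. Cycles on $\fO_{N,Q}$, $\fL_Q$ and their contact-zero versions are defined by smooth pullback.

Let $X'$ be the projective completion of $\cO(1,-1)$, let $D'$ be its zero section, and let $\beta'$ be the class of bidegree $(e,e)$ in $D'$. Then $D'\cdot\beta'=0$.

\begin{lemma}[Projective realization]\label{lem:chart}
The stack $\fU_Q^0$ is open in $\Mbar_{g,n}(X',\beta')$. Its preimages in the spaces of twisted stable maps to $X'_{D',N}$ and of stable logarithmic maps to $(X',D')$, with all contacts zero, are $\fO^0_{N,Q}$ and $\fL^0_Q$. The virtual classes restrict to $[\fO^0_{N,Q}]^{\vir}$ and $[\fL^0_Q]$.
\end{lemma}

\begin{proof}
A point of $\fU^0_Q$ is a stable map to $X'$ that avoids the infinity section and projects to a point of $Q$. These conditions are open. The two geometric spaces are the base changes of $\fO_N^0$ and $\fL^0$ along $\Mbar_{g,n}(X',\beta')\to\fU^0$. Their virtual classes are the virtual pullbacks for $(\Rpi f^*T_{X'}(-\log D'))^\vee$; see \cite[Section~5.2]{ACW} and \cite{AW}. By the Euler sequence, $T_{X'}(-\log D')$ is a quotient of $(\cO(1,0)\oplus\cO(0,1))^{\oplus(a+1)}$ away from infinity. The relative obstructions therefore vanish on $\fU_Q^0$, and virtual pullback is smooth pullback there.
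\end{proof}

It follows that $\fO^0_N\to\fU^0$ and $\fL^0\to\fU^0$ are proper of Deligne--Mumford type, since this holds on every chart.

\begin{lemma}[Charts detect Chow classes]\label{lem:inject}
If $B\to\fU$ is polarized, there is a chart $Q$ for which the pullback $q^*:A_*(B)\to A_*(B_Q)$ is injective.
\end{lemma}

\begin{proof}
Take a power of the polarization on each connected component of $B$. This gives a relatively ample $H$ of constant degree $e$ such that $H$ and $H\otimes M_0$ are fibrewise globally generated with no first cohomology. It defines $B\to\fP'$. Choose $a>\dim B$, and let $p:E\to B$ be the base change of $Q\to\fP'$.

The stack $E$ is the open in the bundle \eqref{eq:bundle} where neither tuple of sections has a common zero. Vanishing of a tuple at a given point imposes $a+1$ conditions, so the complement of $E$ has codimension at least $a$ in every fibre. Its dimension is thus less than the rank of the bundle. Homotopy invariance and excision show that $p^*$ is injective.

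The morphism $q':E\times_BB_Q\to E$ is smooth and representable, and $E\to B_Q$ gives it a section. Gysin pullback along that section is a left inverse of $q'^*$. If $q^*\gamma=0$, then $q'^*p^*\gamma=0$, and hence $\gamma=0$.
\end{proof}

\section{Signed contacts inside contact zero}\label{sec:zero}

The next statement is a variant of \cite[Section~4.3]{BNR} and \cite[Propositions~3.3 and~5.15]{Wang}. We twist away the positive contacts as well as the negative ones.

\begin{proposition}[The signed spaces as zero loci]\label{prop:zero}
There are isomorphisms
\[
 \fO_N\simeq\{s_0(x_p)=0,\ p\in P\}\subset\fO_N^0,\qquad
 \fL\simeq\{t_0(x_p)=0,\ p\in P\}\subset\fL^0,
\]
under which
\[
 [\fO_N]^{\vir}=\delta(s_0)[\fO_N^0]^{\vir},\qquad
 [\fL]^{\refc}=\delta(t_0)[\fL^0].
\]
The maps from these zero loci to $\fU^0$ factor through $\fU^-$, and the resulting maps to $\fU$ are $\tau_N$ and $\varrho$. In particular, $\tau_N$ and $\varrho$ are proper of Deligne--Mumford type.
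\end{proposition}

\begin{proof}
\proofstep{Step 1: twisted maps}
Let $\kappa:\cC\to\cC_0$ remove the stabilizers at the markings. The divisor $\Delta=\sum(\mu_i/N)x_i$ is integral on $\cC$, and $L(-\Delta)=\kappa^*L_0$ for a unique $L_0$ of degree zero. This identifies the stacks of pairs $(\cC,L)$ and $(\cC_0,L_0)$, automorphisms included \cite[Lemma~3.1]{Wang}. Since $|\mu_i|<N$,
\[
 \kappa_*L=L_0(\lfloor\Delta\rfloor)=L_0\Bigl(-\sum_{p\in P}x_p\Bigr).
\]
Thus sections of $L$ are sections of $L_0$ that vanish at the $x_p$. The triangle
\[
 \Rpi L\longrightarrow\Rpi L_0\longrightarrow\bigoplus_{p\in P}x_p^*L_0
\]
gives a compatible triple of obstruction theories, and \cite[Theorem~4.8]{Manolache} gives the cycle identity. On the zero locus, $t_0=s_0^N$ vanishes along $x_p$ to order $N\ge1-\mu_p$. Away from the markings it equals $s^N$. This proves the assertion about $\fU^-$.

\proofstep{Step 2: punctured maps}
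BNR present $\fL$ as a smooth base change of the puncturing substack in the Artin fan of the cone stack of tropical maps \cite[Section~1.4]{BNR}. The cones are defined by edge lengths, vertex heights, and continuity along bounded edges. They do not change if we set each leg slope to zero and subtract it from the degree of the adjacent vertex. The corresponding base change of the whole Artin fan is therefore $\fL^0$.

The puncturing substack is cut out by the line--section pairs associated with the heights of the vertices carrying the $x_p$. By \eqref{eq:constant}, these pull back to $x_p^*(M_0,t_0)$. The refined cycle is by definition the refined intersection of these $m$ divisors, which is $\delta(t_0)[\fL^0]$.

The punctured map is given by $h_0+\sum\mu_i\epsilon_i$, where $\epsilon_i$ is the generator of the characteristic sheaf at $x_i$. Its line bundle is $M_0(\sum\mu_ix_i)$, and its section equals $t_0$ away from the markings. On the zero locus, $t_0$ vanishes identically near each $x_p$ by \eqref{eq:constant}. This gives the factorization through $\fU^-$.
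\end{proof}

\begin{remark}[Why supports are needed]
Applying $\delta(t_0)$ to an identity on $\fU^0$ gives an identity on $\{t_0(x_p)=0\}$. That locus is larger than $\fU^-$, and on it the section of $M$ may have poles. On $\fZ$, however, a section that vanishes at $x_p$ vanishes on the whole component through $x_p$. So the contact-zero comparison must be proved in the Chow group of $\fZ$.
\end{remark}

\section{The constant coefficient with supports}\label{sec:support}

\subsection{The local model}

Let $D$ be smooth and projective, and let $Y$ be the projective completion of a line bundle $\mathcal N$ on $D$. Denote its zero and infinity sections by $D_0$ and $D_\infty$. Fix numerical data for relative maps to $(Y,D_\infty)$ from a nonempty, possibly disconnected curve. Assume that the genera of the connected components add up to at most $g$. Assume also that each connected component has degree zero on $D_0$ and projects to a nonzero class in $D$.

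Let $\mathcal K_N$ be the space of twisted relative maps to $(Y_{D_0,N},D_\infty)$ with these data and with untwisted interior markings. Let $\epsilon$ be its projection to the product of the Kontsevich spaces of $D$.

\begin{lemma}[Vanishing of the local constant coefficient]\label{lem:local}
There are classes $\gamma_j$ independent of $N$ such that $\epsilon_*[\mathcal K_N]^{\vir}=\sum_{j=1}^{2g-1}N^j\gamma_j$ for all large $N$.
\end{lemma}

\begin{proof}
\proofstep{Step 1: the fixed loci}
We localize for the fibrewise action on $Y$, with equivariant parameter $\xi$. The fixed loci are indexed by finitely many bipartite graphs. Their edges $e$ are covers of fibres, of degrees $d_e>0$ bounded independently of $N$. A vertex $v$ over $D_0$, of genus $g_v$ and class $\beta_v$, satisfies
\[
 \mathcal N\cdot\beta_v+\sum_{e\in E(v)}d_e\equiv0\pmod N.
\]
For large $N$ this is an equality. If $v$ has an edge, it follows that $\beta_v\ne0$. If $v$ has none, it is a whole connected component, and again $\beta_v\ne0$. All vertices over $D_0$ are therefore stable.

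The moduli space at $v$ parametrizes stable maps to $D$ with an $N$th root $L$ of $\mathcal N$, of age $1-d_e/N$ at the edge $e$. Let $C_{v,i}(N)$ be the pushforward of $c_i(-\Rpi L)$, capped with the virtual class, to the Kontsevich space of $D$. We use the localization formula of \cite[Section~3]{JPPZ} and \cite[Section~3.2]{TY}. It obtains the contribution of a graph by applying operations independent of $N$ (diagonal pullback, gluing, and a rational factor) to the product of
\begin{equation}\label{eq:vertex}
 \prod_{e\in E(v)}\frac{Nd_e}{\xi+\mathrm{ev}_e^*c_1(\mathcal N)-d_e\psi_e}\;
 \sum_{i\ge0}\Bigl(\frac\xi N\Bigr)^{g_v-1+|E(v)|-i}C_{v,i}(N)
\end{equation}
over the vertices above $D_0$. If the target expands, there is one more factor: the rubber class divided by $-\xi-\Psi$, where $\Psi$ is the cotangent class of the rubber target. Since the class in $D$ is nonzero, at least one factor is present.

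\proofstep{Step 2: the vertex classes}
By \cite[Corollary~11]{JPPZ}, the class $N^{2i-2g_v+1}C_{v,i}(N)$ is eventually polynomial. Its degree is at most $2i$. To see this, use the graph formula from which that corollary is derived. It expresses $C_{v,i}(N)$ in finitely many fixed classes. The coefficient attached to a graph with first Betti number $b$ is $N^{2g_v-1-b}$ times a sum over $N^b$ weightings $w$. Each summand is a polynomial in the bounded quantities $w/N$ and $1/N$. Hence $C_{v,i}(N)=O(N^{2g_v-1})$.

\proofstep{Step 3: the exponents}
Expand \eqref{eq:vertex} in $\xi^{-1}$. By Step~2, it is a sum of fixed classes times monomials $N^A\xi^T$ with
\[
 A=k+g_v-i,\qquad T=g_v-1-i-l,\qquad 0\le k\le2i,\quad l\ge0.
\]
Thus $A-T\ge1$ and $A+T\le2g_v-1$. The rubber factor has $A=0$ and $T\le-1$, so $A-T\ge1$ and $A+T\le-1$. Every monomial in a nonempty product therefore satisfies $A-T\ge1$ and $A+T\le2g-1$. The nonequivariant class is the coefficient of $\xi^0$, for which $1\le A\le2g-1$.
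\end{proof}

\subsection{Degeneration inside the support}

\begin{proposition}[The contact-zero comparison with supports]\label{prop:support}
For each chart $Q$ there are classes $\gamma_j\in A_*(\fZ_Q)$ such that, for all large $N$,
\[
 \tau_{N*}[\fO^0_{N,Q}]^{\vir}
 =\varrho_*[\fL^0_Q]+\sum_{j=1}^{2g-1}N^j\gamma_j
 \qquad\text{in }A_*(\fZ_Q).
\]
\end{proposition}

\begin{proof}
Write $(X,D,\beta)$ for the triple $(X',D',\beta')$ of Lemma~\ref{lem:chart}, and let $Z\subset\Mbar_{g,n}(X,\beta)$ be the preimage of $\fZ$. By that lemma it suffices to prove the corresponding identity of geometric virtual classes in $A_*(Z)$.

\proofstep{Step 1: the degeneration}
Blow up $D\times0$ in $X\times\bbA^1$, and take the $N$th root along the strict transform of $D\times\bbA^1$. The general fibre is $X_{D,N}$. The special fibre is the union of $X$ and $Y_{D_0,N}$ along $D=D_\infty$, where $\mathcal N$ is the normal bundle of $D$. Let $\mathcal F_N\to\bbA^1$ be the proper moduli space of twisted stable maps to expansions of this family \cite{Li,AF}. Projection and stabilization give a proper morphism
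\begin{equation}\label{eq:family}
 \mathcal F_N\longrightarrow\Mbar_{g,n}(X,\beta)\times\bbA^1.
\end{equation}
The special fibre of $\mathcal F_N$ is covered by the spaces obtained by gluing a relative map to $(X,D)$ to a relative map to $(Y_{D_0,N},D_\infty)$. Both sources may be disconnected. The degeneration formula writes its virtual class as the sum of the diagonal pullbacks of the product classes, with rational coefficients independent of $N$. The splittings of the numerical data range over a finite set independent of $N$.

A connected component on the $Y$ side has age zero at all its markings, so its degree on $D_0$ is divisible by $N$. For large $N$ that degree is zero. If its class in $D$ were also zero, it would be constant and would not meet $D_\infty$. It would then be the whole curve, contradicting $\beta\ne0$. Hence every nonempty $Y$ side satisfies the hypotheses of Lemma~\ref{lem:local}.

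\proofstep{Step 2: the image lies in $Z$}
Take a relative map to $(X,D)$. Along all its relative markings, glue connected stable maps to $D$ of nonzero class. We claim that the resulting stable map to $X$ lies in $Z$.

Before stabilization, a component not mapping into $D$ meets $D$ only at nodes. Such a node becomes a smooth point only if it attaches a tree $R$ that is contracted in $X$ and meets the rest of the curve nowhere else. None of the glued curves can lie in $R$, since their classes are nonzero. So $R$ belongs to the source of the relative map and lies in a fibre of the expansion. Its contact order at the node is positive. By predeformability it has positive degree on every level, so it contains a relative marking. A glued curve is attached there and must lie in $R$, which is a contradiction.

The claim shows that the special fibre of $\mathcal F_N$ maps to $Z$. For large $N$ the other fibres do so by Section~\ref{sec:setup}. Thus \eqref{eq:family} has image in $Z\times\bbA^1$.

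\proofstep{Step 3: comparison of the fibres}
Push the virtual class of $\mathcal F_N$ to $Z\times\bbA^1$. Its Gysin restrictions at $0$ and $1$ agree in $A_*(Z)$. The restriction at $1$ is the orbifold class.

At $0$, the splitting with empty $Y$ side gives Li's relative class of $(X,D)$. This has the same pushforward as the logarithmic class, because both are pushforwards of the class of Kim's space \cite[Theorem~1.1]{AMW}. For any other splitting, first apply $\epsilon_*$ on the $Y$ side. The remaining diagonal pullback and gluing are independent of $N$, and the gluing lands in $Z$ by Step~2. Lemma~\ref{lem:local} shows that these splittings contribute only the powers $N,\dots,N^{2g-1}$.
\end{proof}

\subsection{The universal comparison}

\begin{proof}[Proof of Theorem~\ref{thm:universal}]
Choose $Q$ as in Lemma~\ref{lem:inject}, and apply $\delta(t_0)$ to Proposition~\ref{prop:support}. The result is an identity on the locus in $\fZ_Q$ where all $t_0(x_p)$ vanish. As a set, this locus is contained in $\fU_Q^-$. We may therefore push the identity to $\fU_Q$ by \eqref{eq:roof}.

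On $\fO^0_{N,Q}$ we have $t_0=s_0^N$. Equation~\eqref{eq:power} and Proposition~\ref{prop:zero} now give
\[
 N^m\tau_{N*}[\fO_{N,Q}]^{\vir}
 =\varrho_*[\fL_Q]^{\refc}+\sum_{j=1}^{2g-1}N^j\gamma'_j
 \qquad\text{in }A_*(\fU_Q),
\]
with $\gamma'_j$ independent of $N$. All stacks here are Deligne--Mumford. Apply $c$, and commute it with the proper pushforwards and with the smooth pullback to $Q$. We obtain
\[
 q^*\bigl(N^m\tau_{N*}\,c[\fO_N]^{\vir}-\varrho_*\,c[\fL]^{\refc}\bigr)
 =\sum_{j=1}^{2g-1}N^jc(\gamma_j')
 \qquad\text{in }A_*(B_Q).
\]
The injective linear map $q^*$ has a linear left inverse. Applying it proves the theorem.
\end{proof}

\section{Passage from the universal target to \texorpdfstring{$(X,D,W)$}{(X,D,W)}}\label{sec:geometric}

\subsection{Obstruction theories and cosections}

Tangent bundles pulled back by an R-map are understood to be vertical over the curve. Let $\mathcal N_i$ be the normal bundle of $V_i$ in $D$ if $\mu_i\ne0$, and in $X$ if $\mu_i=0$. On the universal curves over $B$ and $\Orb_N$, define
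\[
 \cT=\ker\Bigl(f^*T_X(-\log D)\to\bigoplus_i\mathcal N_i|_{x_i}\Bigr),\qquad
 \cT_N=\ker\Bigl(f_N^*T_{X_{D,N}}\to\bigoplus_i\mathcal N_i|_{x_i}\Bigr).
\]
At a twisted marking, the second arrow uses the invariant part of the tangent space, which is $T_D$. Both arrows are surjective by the hypotheses on $V_i$, so both kernels are vector bundles. The standard deformation theory of sections with point conditions gives perfect obstruction theories
\begin{equation}\label{eq:pots}
 (\Rpi\cT)^\vee\longrightarrow\mathbb L_{B/\fU},\qquad
 (\Rpi\cT_N)^\vee\longrightarrow\mathbb L_{\Orb_N/\fM^{\mathrm{tw}}_{g,n}}.
\end{equation}

The differential of $W$ takes values in $\omega_{\log}$. Since $W$ vanishes on each $V_i$, it sends $\cT$ and $\cT_N$ into $\omega$. As $R^1\pi_*\omega=\cO$, we get cosections
\[
 \sigma:R^1\pi_*\cT\longrightarrow\cO_B,\qquad
 \sigma_N:R^1\pi_*\cT_N\longrightarrow\cO_{\Orb_N}.
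\]
The second is the usual Landau--Ginzburg cosection \cite{CLL,CJR,KP}. By Serre duality, $\sigma$ vanishes at $f$ exactly when $dW:\cT\to\omega_C$ is zero. Its zero locus is therefore $B^{\crit}$.

\begin{lemma}[The cosections vanish on the normal cones]\label{lem:null}
For either theory in \eqref{eq:pots}, the composite $\cO[1]\to\mathbb L$ of the dual cosection with the obstruction theory is zero.
\end{lemma}

\begin{proof}
The section $W(f)$ of $\omega$ defines a morphism $w$ to the total space of the Hodge bundle $\mathbb H$ over $\fM_{g,n}$. This total space is the stack of R-maps to $\bbA^1$ with all markings at the origin, and its obstruction theory is $(\Rpi\omega)^\vee\to\mathbb L_{\mathbb H/\fM_{g,n}}$. Obstruction theories of sections are functorial in the target. The composite in question therefore factors through $w^*\mathbb L_{\mathbb H/\fM_{g,n}}$. This is a vector bundle in degree zero, so it receives no nonzero morphism from $\cO[1]$.
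\end{proof}

In particular, $\sigma_N$ descends to the absolute obstruction sheaf. It defines the cycle $[\Orb_N]^{\vir}_{\loc}$ on its zero locus \cite{KL}.

\subsection{The localized pullback and the final comparison}

We recall the localized virtual pullback of Chang--Kiem--Li \cite[Definition~2.8]{CKL}. The polarization gives a global resolution $\Rpi\cT\simeq[E_0\to E_1]$. For $Y\to\fU$, specialize a class on $Y$ to the normal cone of $B\times_\fU Y\to Y$, and pull it back from $[E_1/E_0]$ to $E_1$. By Lemma~\ref{lem:null}, the result is a class on the kernel of $\sigma:E_1\to\cO$. The Kiem--Li Gysin map then gives
\[
 \psi^!_\sigma:A_*(Y)\longrightarrow A_*(B^{\crit}\times_\fU Y).
\]

\begin{lemma}[Bivariance]\label{lem:bivariant}
The maps $\psi_\sigma^!$ form a bivariant class for $B^{\crit}\to\fU$.
\end{lemma}

\begin{proof}
Specialization commutes with smooth pullback and proper pushforward, as in \cite[Theorem~4.1]{Manolache}. It remains to check the Kiem--Li map on an integral cycle in $\ker\sigma$. If the cycle lies over $\{\sigma=0\}$, this is the ordinary Gysin map.

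Otherwise one blows up the ideal of $\sigma$, with exceptional divisor $\Delta$. The strict transform of the cycle lies in the vector bundle $\ker(E_1\to\cO(-\Delta))$. One applies the Gysin map of that bundle, intersects with $-\Delta$, and pushes down \cite[Section~2]{KL}. A smooth or proper map of bases induces a map of the same kind between the blowups, under which $\Delta$ and the bundle pull back. Taking strict transforms commutes with smooth pullback and with proper pushforward of such cycles. So do the remaining three operations.
\end{proof}

We define
\[
 [\Punct]^{\refc}_{\loc}=\psi_\sigma^![\fL]^{\refc}.
\]
Its dimension is $3g-3+n-m+\chi(C,\cT)$. When $W=0$, the operation $\psi^!_\sigma$ is the ordinary virtual pullback, and this is BNR's definition.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The relative tangent bundle of $X_{D,N}$ over the root of $\Acal$ is the pullback of $T_X(-\log D)$. The tangent complex of the root of $\Acal$ pulls back to $[\cO\to L]$, in degrees $-1$ and $0$. Imposing the point conditions and pushing forward gives a triangle
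\[
 \tau_N^*\Rpi\cT\longrightarrow\Rpi\cT_N\longrightarrow\Rpi[\cO\to L].
\]
As for ordinary twisted maps \cite[Section~5.2]{ACW}, its dual is a compatible triple for $\Orb_N\to\fO_N\to\fM^{\mathrm{tw}}_{g,n}$. By the chain rule, the restriction of $\sigma_N$ to the first term is $\tau_N^*\sigma$. In particular, the zero locus of $\sigma_N$ lies over $B^{\crit}$.

For a compatible triple with a cosection on the total obstruction sheaf, the localized pullback of the virtual class of the base is the pushforward of the Kiem--Li cycle \cite[Theorem~2.9 and Remark~2.12]{CKL}. Therefore
\[
 \tau_{N*}[\Orb_N]^{\vir}_{\loc}=\tau_{N*}\psi^!_\sigma[\fO_N]^{\vir}
 \qquad\text{in }A_*(B^{\crit}).
\]
By Lemma~\ref{lem:inject}, this equality may be checked on a chart, so only the Deligne--Mumford case of that theorem is needed. Now apply Theorem~\ref{thm:universal} to $B^{\crit}\to\fU$ and $c=\psi_\sigma^!$.
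\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:GW}]
Take the trivial action, $W=0$, and $B=B_\Gamma$, with $V_i=D$ for $\mu_i\ne0$ and $V_i=X$ otherwise. The universal curve is polarized by $\omega_{\log}\otimes f^*\cO_X(3)$. The spaces \eqref{eq:spaces} are $\Punct_\Gamma(X\mid D)$ and $\Mbar_\Gamma(X_{D,N})$ with their usual cycles, and $B^{\crit}=B_\Gamma$. Theorem~\ref{thm:main} equates the outer terms. The constant coefficient equals $\mathfrak c_\Gamma(X/D)$ by \cite[Theorem~3.13]{FWY}.
\end{proof}

\section{The affine line and residueless differentials}\label{sec:line}

Take $X=\bbA^1$ with weight one, $D=V_i=\{0\}$, the coordinate as $W$, and $\mu_i=\alpha_i+1$. Put $S=\Mbar_{g,n}$, and let $B$ be the Hodge bundle $\mathbb H$ over $S$, with tautological differential $\eta$. Then $\cT=\cO$, the cosection $\sigma$ on $R^1\pi_*\cO=\mathbb H^\vee$ is pairing with $\eta$, and $B^{\crit}=S$.

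The space $\Orb_N$ parametrizes stable $N$-spin curves of type \eqref{eq:insertions} with a section $s$ of the spin bundle, and $\sigma_N$ is multiplication by $Ns^{N-1}$. This is the Chang--Li--Li construction of Witten's class \cite{CLL}. In the normalization of \cite{PPZ}, where the genus-zero class is the Euler class of the dual of $R^1\pi_*L$, it reads
\begin{equation}\label{eq:CLL}
 \Wit_g^N(\alpha)=(-1)^{g-1+m}N^{1-g}\,\tau_{N*}[\Orb_N]^{\vir}_{\loc}.
\end{equation}
Localization matters here: pushing a class from $S$ into $B$ retains only its product with $\lambda_g$.

\subsection{A presentation of the punctured space}

Put $K=\omega(-\sum\alpha_ix_i)$. Let $J\to S$ be the semiabelian scheme of line bundles of multidegree zero, rigidified at $x_1$. Tensoring with $K$ gives a smooth morphism $J\to\fP$ of relative dimension one. The map $B\to\fU$, with its obstruction theory, is the base change of the composite $S\xrightarrow{0}J\to\fP$. Thus $\psi^!_\sigma$ is smooth pullback to $J$, followed by the localized Gysin map $0^!_\sigma$ of the zero section, whose normal bundle is $\mathbb H^\vee$.

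The stack $J\times_\fP\fL^0$ is reduced, Deligne--Mumford, of finite type, and of pure dimension $3g-2+n$. Let $A$ be a resolution that is an isomorphism over its smooth locus. On $A$, put $(\Lambda_p,u_p)=x_p^*(M_0,t_0)$ for $p\in P$, and set
\[
 A^-=\{u_p=0,\ p\in P\},\qquad G=A^-\times_JS.
\]
Give $A^-$ its virtual class as a zero locus in $A$. By Proposition~\ref{prop:zero} and Lemma~\ref{lem:bivariant}, the cycle $[\Punct]^{\refc}_{\loc}$ is the pushforward of $0^!_\sigma[A^-]^{\vir}$.

Let $I$ be the ideal of $G$ in $A$. The defining equations give a surjection
\[
 F^\vee\longrightarrow I/I^2,\qquad F=\mathbb H^\vee\oplus\bigoplus_{p\in P}\Lambda_p.
\]
Hence $G$ has a perfect obstruction theory compatible with that of $A^-$, with obstruction sheaf $\operatorname{coker}(T_A|_G\to F)$. Its virtual dimension is
\[
 d=2g-2+n-m.
\]

Over $G$ there is an isomorphism $M_0\simeq K$, which takes $t_0$ to $\eta$. By \eqref{eq:constant}, an element of $\Lambda_p$ extends canonically to a section of $K$ near $x_p$, that is, to a meromorphic differential. Taking its residue defines
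\[
 \rho_p:\Lambda_p\longrightarrow\cO_G.
\]

\begin{lemma}[The residue cosection]\label{lem:residue}
For a universal choice of sign, $\sigma'=(\eta,\pm(\rho_p)_{p\in P}):F\to\cO_G$ descends to the obstruction sheaf of $G$.
\end{lemma}

\begin{proof}
We show that $\sigma'$, as a section of $F^\vee$, maps to zero in $I/I^2$. Work \'etale locally on $A$ near a point of $G$. Choose disjoint sections $q_1,\dots,q_g$ in the smooth unmarked locus such that $\mathbb H\to\bigoplus_j\omega|_{q_j}$ is an isomorphism. Let $z_j$ be a relative coordinate centred at $q_j$.

Up to a universal sign, this evaluation map is the codifferential of the Abel map $(q_j')\mapsto\cO(\sum q_j'-\sum q_j)$ at $(q_j)$. The Abel map is therefore \'etale there. So there are sections $q_j'=\{z_j=y_j\}$, with $y_j$ functions on $A$, and an isomorphism
\[
 M_0\simeq K\Bigl(\sum_jq_j'-\sum_jq_j\Bigr)
\]
extending the one on $G$. After trivializing the $\Lambda_p$, the ideal $I$ is generated by the $y_j$ and the $u_p$.

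The section $t_0$ is now a relative meromorphic differential with poles only at the $q_j'$ and the $x_p$. Near $q_j$ it has the form $b_j(z_j)\,z_j(z_j-y_j)^{-1}dz_j$ with $b_j$ regular. Near $x_p$ it equals $u_pe_p$, where $e_p$ is the local generator of $M_0$ given by \eqref{eq:constant}. The residue theorem yields
\[
 \sum_jy_j\,b_j(y_j)+\sum_{p\in P}u_p\Res_{x_p}e_p=0\qquad\text{in }\cO_A.
\]
On $G$ we have $\eta(q_j)=b_j(0)\,dz_j$ and $\Res_{x_p}e_p=\rho_p$. Modulo $I^2$, the first sum is thus the image of $\eta\in\mathbb H$, up to the sign above, and the second is the image of $(\rho_p)$.
\end{proof}

The cosection $\sigma'$ restricts to $\sigma$ on $\mathbb H^\vee$. By \cite[Theorem~2.9]{CKL}, the class $0^!_\sigma[A^-]^{\vir}$ is the pushforward of the Kiem--Li cycle
\[
 [G]^{\vir}_{\sigma'}\in A_d(G'),\qquad
 G'=\{\eta=0,\ \rho_p=0\text{ for }p\in P\}\subset G.
\]
The stack $G'$ is proper over $S$. Let $T\subset S$ be its image.

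\subsection{The support and its multiplicity}

We use two standard facts about differentials with prescribed orders on smooth $k$-pointed curves of genus $h$.
\begin{enumerate}[label=(\roman*)]
\item The locus in $\mathcal M_{h,k}$ where the prescribed divisor is canonical is smooth, with its scheme structure as a fibre of the Abel--Jacobi section. Its dimension is $2h-2+k$ if there are no poles, and $2h-3+k$ otherwise \cite{Pol,FP,Sch}.
\item The periods over $H_1(C\setminus\{\text{poles}\},\{\text{other markings}\})$ are local coordinates on the space of such differentials \cite[Section~2]{BCGGM}. In these coordinates the residues are linear functions, and their only linear relation is that they sum to zero.
\end{enumerate}
The following count is modelled on the one for twisted canonical divisors in \cite{FP}.

\begin{lemma}[The boundary has smaller dimension]\label{lem:boundary}
The locus $T\setminus\mathcal M_{g,n}$ has dimension less than $d$.
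\end{lemma}

\begin{proof}
Take a point of $G'$, and let $C_v$ be the normalization of a component, with genus $g_v$ and $n_v$ special points. The logarithmic structure gives $M_0|_{C_v}\simeq\cO(\sum_ek_eq_e)$, where the $q_e$ are the branches of nodes and the $k_e$ are the outgoing slopes of $h_0$. Under this isomorphism the local generators in \eqref{eq:constant} are constant multiples of the rational section $1$.

Since $M_0\simeq K$, that section is a nonzero meromorphic differential $\eta_v$ on $C_v$. It has order $\alpha_i$ at $x_i$, order $k_e-1$ at $q_e$, and no other zeros or poles. The equations $\rho_p=0$ say that it has no residue at any of the $m_v$ marked poles on $C_v$.

Put $\varepsilon_v=1$ if $\eta_v$ has a pole at some $q_e$, and $\varepsilon_v=0$ otherwise. By (ii), the residue equations impose $m_v$ conditions if $\varepsilon_v=1$, and $\max(m_v-1,0)$ conditions if $\varepsilon_v=0$. Together with (i), this shows in every case that the pointed curve $C_v$ moves in a family of dimension at most
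\[
 2g_v-2+n_v-m_v-\varepsilon_v.
\]
These numbers add up to $d-\sum_v\varepsilon_v$. The slopes at the two branches of a node are opposite, so the two orders add up to $-2$, and one of them is negative. A singular curve therefore has $\sum_v\varepsilon_v\ge1$. Only finitely many graphs and slopes occur, because $G'$ is of finite type.
\end{proof}

\begin{proposition}[The punctured cycle of the affine line]\label{prop:line}
In $A_d(S)$ we have $\varrho_*[\Punct]^{\refc}_{\loc}=(-1)^{m-1}[\Hbar^{\res}_g(\alpha)]$.
\end{proposition}

\begin{proof}
The left side comes from $A_d(T)$. By Lemma~\ref{lem:boundary} and excision, it suffices to compute $[G]^{\vir}_{\sigma'}$ over $\mathcal M_{g,n}$. There $\fL^0=\mathcal M_{g,n}\times\Acal$, and $A$ is the total space of the line bundle $\Lambda=x_1^*K$. Every $(\Lambda_p,u_p)$ is the tautological pair $(\Lambda,u)$. Let $\mathcal H\subset\mathcal M_{g,n}$ be the smooth locus of (i) for the orders $\alpha$.

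We use the following consequence of the definition of the Kiem--Li cycle. On a smooth stack with an obstruction bundle of rank $r$ and a cosection transverse to zero, it is $(-1)^r$ times the class of the zero locus. Indeed, for $r\ge1$ the blowup formula gives the multiplicity $-\int_{\bbP^{r-1}}c_{r-1}(\Omega(1))=(-1)^r$.

If $m=0$, then $G$ is the total space of $\Lambda|_{\mathcal H}$, which is smooth of dimension $d+1$. The obstruction bundle has rank one. Locally $\eta=u\eta_0$ with $\eta_0$ a nonzero differential, so the cosection vanishes simply along $u=0$. The cycle is $-[\mathcal H]$.

If $m>0$, then $G=\mathcal H$, embedded in the zero section of $\Lambda$. Now $\mathcal H$ has codimension $g$ in $\mathcal M_{g,n}$, so the image of $T_A\to F$ is the sum of $\mathbb H^\vee$ and the diagonal copy of $\Lambda$. The obstruction bundle is $\Lambda^{\oplus m}/\Lambda$, of rank $m-1$. The cosection is given by the residues and is transverse to zero by (ii). The cycle is $(-1)^{m-1}[\mathcal H^{\res}_g(\alpha)]$.
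\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:witten}]
By \eqref{eq:CLL},
\[
 N^{g-1+m}\Wit^N_g(\alpha)=(-1)^{g-1+m}\,N^m\tau_{N*}[\Orb_N]^{\vir}_{\loc}.
\]
Theorem~\ref{thm:main} gives polynomiality and the degree bound. By Proposition~\ref{prop:line}, the constant coefficient is $(-1)^{g-1+m}(-1)^{m-1}[\Hbar_g^{\res}(\alpha)]=(-1)^g[\Hbar_g^{\res}(\alpha)]$.
\end{proof}

\begin{example}[A check in genus one]
Let $\alpha=(k,-k)$ with $k\ge2$. The genus-zero four-point spin invariant is $N^{-1}\min_i\{a_i,N-1-a_i\}$ when $\sum a_i=2N-2$. For large $N$, the genus-one topological recursion relation therefore gives
\[
 N\int_{\Mbar_{1,2}}\psi_1\Wit_1^N(k,-k)
 =\frac1{24}\sum_{b=0}^{N-2}\min(k-1,\,b,\,N-2-b)
 =\frac{(k-1)(N-k-1)}{24}.
\]
This has degree $2g-1=1$ and constant coefficient $-(k^2-1)/24$. On the other side, $\Hbar_1^{\res}(k,-k)$ is the closure of the locus of nonzero $k$-torsion points, on which $\psi_1$ has degree $(k^2-1)/24$. This agrees with Theorem~\ref{thm:witten}.
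\end{example}

\end{document}
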